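\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\mh}{\sqrt\mu}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\pk}{\mathbb P}
\newcommand{\NN}{\mathcal N}
\newcommand{\MM}{\mathcal M}
\newcommand{\AAA}{\mathcal A}
\newcommand{\fs}{\mathfrak F}
\newcommand{\fb}{\mathscr F}
\newcommand{\bl}{\mathscr B}
\newcommand{\dd}{\mathfrak d}
\newcommand{\ls}{\lesssim}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title{Sharp Hydrodynamic Limit and Boundary Layer of the Steady Boltzmann Equation in General Domains}
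\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the steady hard-sphere Boltzmann equation with diffuse reflection in any bounded smooth domain of $\R^2$ or $\R^3$. The wall Maxwellian differs from equilibrium by $O(\e)$, where $\e$ is the Knudsen number, and the constant in $O(\e)$ is arbitrary. We show that positive solutions exist and converge in $L^\infty$ to steady Navier-Stokes-Fourier flows. At a nonzero nondegenerate flow the error is exactly of order $\e^2$, and the expansion with slip conditions and Knudsen layer holds up to $O(\e^3)$. The main tool is an $L^\infty$ estimate for the linearized equation which is uniform in $\e$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Problem Presentation}

Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded connected $C^\infty$ domain with outward unit normal $n$. Put $\gamma_\pm=\{(x,v)\in\p\Omega\times\R^d:\pm v\cdot n>0\}$. We seek $\fs^\e(x,v)$ such that
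\begin{equation}\label{large}
\left\{\begin{array}{l}
\e v\cdot\nabla_x\fs^\e=Q[\fs^\e,\fs^\e]\quad\text{in }\Omega\times\R^d,\qquad \iint\fs^\e\,dv\,dx=|\Omega|,\\[1mm]
\fs^\e=\sqrt{2\pi}\,\mu_b^\e\int_{\xi\cdot n>0}\fs^\e(x,\xi)\,\xi\cdot n\,d\xi\quad\text{on }\gamma_- .
\end{array}\right.
\end{equation}
The collision operator is
\[
Q[F,G]=q_0\int_{\R^d}\int_{\mathbb S^{d-1}}|(v-\xi)\cdot\omega|\,\big(F(\xi')G(v')-F(\xi)G(v)\big)\,d\omega\,d\xi ,
\]
where $q_0>0$, $v'=v-((v-\xi)\cdot\omega)\omega$ and $\xi'=\xi+((v-\xi)\cdot\omega)\omega$. The wall Maxwellian is
\[
\mu_b^\e=(2\pi)^{-d/2}(\theta_b^\e)^{-(d+1)/2}\exp\big(-|v-u_b^\e|^2/(2\theta_b^\e)\big).
\]
We assume that, uniformly on $\p\Omega$,
\begin{equation}\label{wall}
u_b^\e=\e u_{b,1}+\e^2u_{b,2}+O(\e^3),\qquad \theta_b^\e=1+\e\theta_{b,1}+\e^2\theta_{b,2}+O(\e^3),\qquad u_b^\e\cdot n=0,
\end{equation}
with smooth coefficients of any size. Then $\sqrt{2\pi}\int_{v\cdot n<0}\mu_b^\e|v\cdot n|\,dv=1$, so no mass crosses the wall. A total mass $M_0|\Omega|$ is reduced to our case by dividing $\fs^\e$ and $\e$ by $M_0$.

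\subsection{Linearization}

Let $\mu=(2\pi)^{-d/2}e^{-|v|^2/2}$, and write $\fs^\e=\mu+\mh f^\e$ with $f^\e=\e g$. Define
\begin{gather*}
\Gamma[f,g]=\frac{Q[\mh f,\mh g]+Q[\mh g,\mh f]}{2\mh},\qquad \LL f=-2\Gamma[\mh,f],\qquad h^\e=\frac{\mu_b^\e-\mu}{\e\mh},\\
z[f]=\sqrt{2\pi}\int_{v\cdot n>0}f\mh\,v\cdot n\,dv,\qquad \PP f=z[f]\mh,\qquad \PP^\e f=\PP f+\e z[f]h^\e .
\end{gather*}
Then \eqref{large} becomes
\begin{equation}\label{small}
\e v\cdot\nabla_xg+\LL g=\e\Gamma[g,g],\qquad g=\PP^\e g+h^\e\ \text{ on }\gamma_-,\qquad\iint g\mh=0 .
\end{equation}
Fix $0<\varrho<1/4$ and let $w=e^{\varrho|v|^2}$. We work in the Banach space $X$ with norm $\|f\|=\esssup w|f|$. The same symbol is used for functions on $\gamma_-$ and for functions of $v$ alone.

\subsection{Background and Methods}

\subsubsection{Asymptotic Analysis}

The formal theory, presented in Sone's book \cite{Sone}, predicts
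\[
f^\e=\e F_1+\e^2(F_2+\fb)+O(\e^3).
\]
Here $F_1$ is given by a Navier-Stokes-Fourier flow with no-slip boundary values, $F_2$ satisfies slip conditions, and $\fb$ is a Knudsen layer solving the flat Milne problem of \cite{BCN}. The layer is singular at grazing velocities. Wu and Guo \cite{WuGuo} showed, for neutron transport in a disk, that the flat layer can fail to approximate the solution in $L^\infty$.

\subsubsection{Previous Results}

Esposito, Guo, Kim and Marra \cite{EGKM} proved the limit in $L^2$ for small data in general three-dimensional domains. Uniform convergence has been obtained for small data in convex domains, by means of a Milne problem with geometric correction. The error $f^\e-\e F_1$ is $O(\e^{2-\delta})$ in two dimensions by Wu \cite{Wu}, and $O(\e^{4/3-\delta})$ in three dimensions by Wu and Ouyang \cite{WuOuyang}. These are the best rates known to us.

Ouyang and Wu \cite{OuyangWu} proved $L^2$ convergence for in-flow data in general domains, and they describe $L^\infty$ convergence in non-convex domains as out of reach of the geometric correction. Their recent $L^\infty$ theory in convex polygons \cite{Polygon} concerns neutron transport and uses a comparison principle, which $\LL$ does not have. Special geometries allow more: see \cite{AN} for Taylor-Couette flow and \cite{DLYZ} for slip conditions in a channel.

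\subsubsection{Methods}

The remainder estimates in \cite{EGKM,Wu,WuOuyang} lose a power of $\e$ in passing from a global $L^p$ norm to $L^\infty$. We avoid global norms.

\begin{itemize}
\item \textbf{Remainder estimates.} We bound the largest $L^2$ average of the solution over balls of radius $M\e$, for a large fixed $M$. A local energy inequality shows that at scale $r$ the non-fluid part is smaller than this average by a factor $\e/r$. The fluid part is recovered by duality with the Stokes Green function, and the errors are summable over dyadic scales. The test functions for the duality are those of Guo and Wu \cite{GuoWu} and Ouyang and Wu \cite{OuyangWu}, who use them in global estimates. The last step, from averages to $L^\infty$, is Guo's argument \cite{Guo}. The resulting Theorem \ref{linear} is analogous to the uniform estimates of Avellaneda and Lin \cite{AL} in homogenization.
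\item \textbf{Boundary layer.} We keep the flat Milne problem and never differentiate its solution in $v$. Instead we apply Duhamel's formula to it twice along the true characteristics. This leaves a bounded residual of the right size, whatever the sign of the curvature.
\item \textbf{Large data.} The linear solution operator converges to the Stokes-Fourier one in operator norm. Leray's degree argument therefore carries over to the Boltzmann equation.
\end{itemize}

\subsection{Main Theorem}

For a vector field $u$ and a function $\theta$ with mean $\bar\theta$ over $\Omega$, set
\[
\MM(u,\theta)=\Big(\bar\theta-\theta+u\cdot v+\theta\frac{|v|^2-d}2\Big)\mh .
\]
The density $\rho=\bar\theta-\theta$ has mean zero and obeys the Boussinesq relation. Let $\mathcal Z$ be the set of all $F_1=\MM(u,\theta)$ such that
\begin{equation}\label{NSF}
\left\{\begin{array}{l}
u\cdot\nabla u-\gamma_1\Delta u+\nabla p=0,\qquad\dv u=0,\qquad u\cdot\nabla\theta-\gamma_2\Delta\theta=0\quad\text{in }\Omega,\\
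u=u_{b,1},\qquad\theta=\theta_{b,1}\quad\text{on }\p\Omega,
\end{array}\right.
\end{equation}
with $\gamma_1,\gamma_2>0$ defined in \eqref{gamma}. This set is nonempty and compact, and its elements are smooth. We call $F_1$ \emph{nondegenerate} if $U=0$ is the only solution of
\[
u\cdot\nabla U+U\cdot\nabla u-\gamma_1\Delta U+\nabla p=0,\qquad\dv U=0,\qquad U|_{\p\Omega}=0 .
\]

\begin{theorem}\label{main}
Assume \eqref{wall}.
\begin{enumerate}
\item[(i)] There are $R_0,\alpha>0$ such that, for every $R\ge R_0$ and $\e\le\e_0(R)$, problem \eqref{large} has a solution with $\|f^\e\|\le R\e$. Every such solution has $\fs^\e>0$ almost everywhere, and
\[
\min_{F_1\in\mathcal Z}\|f^\e-\e F_1\|\le C(R)\,\e^{1+\alpha}.
\]
\item[(ii)] Let $F_1\in\mathcal Z$ be nondegenerate. There is $\delta_0>0$ such that, for small $\e$, exactly one solution satisfies $\|f^\e-\e F_1\|\le\delta_0\e$. For this solution
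\[
\|f^\e-\e F_1\|\le C\e^2 .
\]
Unless $u_{b,1}$ and $\theta_{b,1}$ both vanish identically, also $\|f^\e-\e F_1\|\ge c\e^2$ for some $c>0$.
\item[(iii)] Let $F_2$, the flat layer $\fb^\e$ and the corrected layer $\bl^\e$ be as in Section \ref{sec3}. The solution in \textup{(ii)} satisfies
\begin{gather*}
\big\|f^\e-\e F_1-\e^2(F_2+\bl^\e)\big\|\le C\e^3,\\
\esssup_{x\in\Omega}\int_{\R^d}(1+|v|)^k\big|f^\e-\e F_1-\e^2(F_2+\fb^\e)\big|\,dv\le C(k)\,\e^3\quad\text{for all }k\ge0 .
\end{gather*}
\end{enumerate}
\end{theorem}

\begin{remark}
If $u_{b,1}$ is small in $H^{1/2}(\p\Omega)$, with $\theta_{b,1}$ arbitrary, then the usual energy estimate shows that $\mathcal Z$ is a single nondegenerate point \cite[Chapter IX]{Galdi}. In that case \textup{(ii)} and \textup{(iii)} apply, and the solution in \textup{(i)} is unique. This includes the small data of \cite{Wu,WuOuyang}. Their weights $(1+|v|^2)^{\vartheta/2}e^{\varrho'|v|^2}$ are covered by taking $\varrho>\varrho'$.
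\end{remark}

\begin{remark}
The last estimate says that the flat layer gives the polynomial velocity moments of $\fs^\e$ to order $\e^3$, uniformly up to the wall. We do not determine the best exponent $\alpha$ at degenerate flows, and we claim no uniqueness outside the stated balls.
\end{remark}

Constants $C,c>0$ do not depend on $\e$, and $a\ls b$ means $a\le Cb$. We write $f\preceq a$ if for \emph{every} $\varrho'<1/4$ there is $C$ with $|f|\le Ca\,e^{-\varrho'|v|^2}$. Decay rates $c$ appearing in $a$ may depend on $\varrho'$. This notation absorbs powers of $\br v=(1+|v|^2)^{1/2}$. Finally, $\dd(x)=\operatorname{dist}(x,\p\Omega)$, $\eta=\dd/\e$, and $\Omega_r(x_0)=\Omega\cap B_r(x_0)$.

Section \ref{sec2} collects facts on the collision and Stokes operators. Section \ref{sec3} constructs the expansion, and Section \ref{sec4} proves the uniform linear estimate. Sections \ref{sec5} and \ref{sec6} treat the boundary layer. Theorem \ref{main} is proved in Section \ref{sec7}.

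\section{Preliminaries}\label{sec2}

\subsection{Linearized Boltzmann Operator}

We use the following classical facts \cite[Chapter 3]{Glassey}. The operator $\LL=\nu-K$ is self-adjoint in $L^2_v$ and commutes with orthogonal transformations. The function $\nu$ is radial and Lipschitz, with $\nu_0\br v\le\nu\ls\br v$. The orthogonal projection onto the null space $\NN$ of $\LL$ is
\[
\pk f=\Big(\rho+u\cdot v+\theta\frac{|v|^2-d}2\Big)\mh,\qquad f^\perp=f-\pk f .
\]
With $\br{\cdot,\cdot}$ the inner product of $L^2_v$ and $|f|_\nu^2=\br{\nu f,f}$, we have $\br{\LL f,f}\ge c|f^\perp|_\nu^2$. Also $\pk\Gamma=0$. Conservation of energy gives
\begin{equation}\label{bilinear}
\|\Gamma[f,g]/\nu\|\ls\|f\|\,\|g\|,
\end{equation}
separately for the gain and loss parts. Write $K=K_2-K_1$, where $K_2$ is the gain part, and let $k=k_2-k_1$ be the kernels.

\begin{lemma}\label{kernel}
\textup{(a)} For $0\le\varrho<1/4$ and $b=\xi-v$, both $k$ and $k_2$ satisfy
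\begin{equation}\label{kbound}
\Big(\frac{|b|}{\br v}|k(v,\xi)|+\frac{|b|^2}{\br v^2}|\nabla_vk(v,\xi)|\Big)\frac{w(v)}{w(\xi)}\ls\exp\Big(-c|b|^2-c\frac{(v\cdot b)^2}{|b|^2}\Big).
\end{equation}
\textup{(b)} We have $\|Kf\|+\|K_2f\|\ls\|f\|$. For every $\delta>0$,
\[
w\nu^{-1}|Kf|\le\delta\|f\|+C(\delta)\int|f|\mh\,d\xi .
\]
If $\pk S=0$, then $\|\LL^{-1}S\|\ls\|S/\nu\|$, where $\LL^{-1}S\in\NN^\perp$.

\noindent\textup{(c)} Let $f\preceq1$. Then $Kf(v)-Kf(v')\preceq|v-v'|^{1/2}$ for $|v-v'|\le1$. If $f$ also satisfies this H\"older bound, then $Kf(v)-Kf(v')\preceq|v-v'|$ whenever $|v|=|v'|$ and $|v-v'|\le1$.

\noindent\textup{(d)} If $f\preceq\kappa(v\cdot e)$ for a unit vector $e$, then $Kf\preceq\int_\R|t-v\cdot e|^{-1/4}e^{-ct^2}\kappa(t)\,dt$.
\end{lemma}

\begin{proof}
Let $s=v\cdot b/|b|+|b|/2$, and let $v_\perp$ be the projection of $v$ on $b^\perp$. In Carleman's variables,
\[
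k_1=C|b|\sqrt{\mu(v)\mu(\xi)},\qquad
k_2=\frac C{|b|}e^{-|b|^2/8-s^2/2}\int_{b^\perp}\big(|a|^{3-d}+|b|^{3-d}\big)e^{-|a+v_\perp|^2/2}\,da .
\]
The last integral is a Lipschitz function of $(|v_\perp|,|b|)$, and $|\nabla_vs|+|\nabla_vv_\perp|\ls1+|v|/|b|$. Moreover $w(v)/w(\xi)=e^{-2\varrho|b|s}$, and the form $|b|^2/8+s^2/2+2\varrho|b|s$ is positive definite. This proves (a).

Integration over the direction of $b$ in \eqref{kbound} gains a factor $\br v^{-1}$, so $K$ and $K_2$ are bounded. Consequently $\nu^{-1}K$ is a norm limit of operators with continuous compactly supported kernels. This gives the second claim of (b), and the Fredholm alternative gives the third.

For (c), put $t=|v-v'|$. Bound the two kernels separately on $|\xi-v|\le2t$, and use the gradient bound elsewhere. The result is $t^{d-1}+t\log(2/t)\ls t^{1/2}$. If $|v|=|v'|$, we may first replace $f(\xi)$ by $f(\xi)-f(v)$, because $K1$ is radial. The extra factor $|\xi-v|^{1/2}$ then removes the logarithm.

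For (d), use $|b|^{-1}\le|b\cdot e|^{-1/4}|b-(b\cdot e)e|^{-3/4}$ and integrate over $e^\perp$.
\end{proof}

\subsection{Stokes-Fourier System}

Put $A=(v\otimes v-|v|^2I/d)\mh$ and $B=\frac12v(|v|^2-d-2)\mh$. Let $\hat A=\LL^{-1}A$ and $\hat B=\LL^{-1}B$. By symmetry, $\br{\hat A,B}=\br{\hat B,A}=0$ and
\begin{equation}\label{gamma}
\br{\hat A_{ij},A_{kl}}=\gamma_1\big(\delta_{ik}\delta_{jl}+\delta_{il}\delta_{jk}-\tfrac2d\delta_{ij}\delta_{kl}\big),\qquad\br{\hat B_i,B_j}=\tfrac{d+2}2\gamma_2\delta_{ij}.
\end{equation}
If $f=\MM(u,\theta)$ and $\dv u=0$, then $v\cdot\nabla_xf=A:\nabla u+B\cdot\nabla\theta\in\NN^\perp$. Moreover, as in \cite{BGL},
\begin{equation}\label{quad}
\Gamma[f,f]=\tfrac12\LL[f^2/\mh],\qquad\br{\hat A,\Gamma[f,f]}=u\otimes u-\tfrac1d|u|^2I,\qquad\br{\hat B,\Gamma[f,f]}=\tfrac{d+2}2\theta u .
\end{equation}
For $S$ with $\pk S=0$, consider
\begin{equation}\label{SF}
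-\gamma_1\Delta u+\nabla p=-\dv\br{\hat A,S},\qquad\dv u=0,\qquad-\tfrac{d+2}2\gamma_2\Delta\theta=-\dv\br{\hat B,S}.
\end{equation}
Define $T_0S=\MM(u,\theta)$, where $(u,\theta)$ is the solution with zero boundary values. The $L^p$ theory of the Stokes system \cite[Chapter IV]{Galdi} gives $\|(u,\theta)\|_{W^{1,p}}\le C(p)\|S/\nu\|$ for $1<p<\infty$. Hence $T_0$ is compact into $X$.

We also need the Green matrix $G(x,y)$ and the Green pressure $\Pi(x,y)$ of the Stokes Dirichlet problem, with pole $y$ and $\int\Pi\,dx=0$. They vanish for $y\in\p\Omega$, and by Solonnikov's estimates \cite{Sol} (see also \cite{ChoiDong}),
\begin{equation}\label{sol}
|\nabla_xG|+|\Pi|\ls|x-y|^{1-d},\qquad|\nabla_x^2G|+|\nabla_y\nabla_xG|+|\nabla_y\Pi|\ls|x-y|^{-d}.
\end{equation}
The Green function of the Laplacian satisfies the same bounds as $G$.

\begin{lemma}\label{green}
Let $H(x,y)=\min\{|x-y|^{1-d},\,\dd(y)|x-y|^{-d}\}$. Then $|\nabla_xG|+|\Pi|\ls H$, and
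\begin{equation}\label{Hint}
\int_{\p\Omega}H(x,y)\,dS_x\ls1,\qquad\int_\Omega(1+\eta(x))^{-2}H(x,y)\,dx\ls\e .
\end{equation}
Smooth solutions of \eqref{SF} with $S=0$ satisfy $\|(u,\theta)\|_{L^\infty(\Omega)}\ls\|(u,\theta)\|_{L^\infty(\p\Omega)}$.
\end{lemma}

\begin{proof}
Let $a=\dd(y)$. If $a\le|x-y|/2$, integrate the bounds on $\nabla_y\nabla_xG$ and $\nabla_y\Pi$ along the normal segment from $\p\Omega$ to $y$. Otherwise the first claim is immediate.

Where $|x-y|\ge a/2$ we have $H\ls a(a+|x-y|)^{-d}$. The integral of this function over $\p\Omega$, or over any nearby parallel surface, is bounded. The ball $|x-y|<a/2$ contributes at most $Ca(1+a/\e)^{-2}\ls\e$ to the second integral in \eqref{Hint}. Points outside a fixed collar of $\p\Omega$ contribute $O(\e^2)$. This proves \eqref{Hint}. The last claim follows from Green's representation formula and the first bound in \eqref{Hint}.
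\end{proof}

\subsection{Mild Formulation}

Let $t_b(x,v)=\inf\{s>0:x-\e sv\notin\Omega\}$ and $x_b=x-\e t_bv$. Suppose that $f\in X$ and that $J=\e v\cdot\nabla_xf+\nu f$ lies in $\nu X$. Then $f$ has traces on $\gamma_\pm$ bounded by $\|f\|/w$, Green's identity holds, and almost everywhere in $\Omega\times\R^d$ and on $\gamma_+$,
\begin{equation}\label{duhamel}
f(x,v)=e^{-\nu t_b}f(x_b,v)+\int_0^{t_b}e^{-\nu s}J(x-\e sv,v)\,ds .
\end{equation}
All solutions are understood in this sense.

\section{Asymptotic Analysis}\label{sec3}

In this section $F_1=\MM(u,\theta)\in\mathcal Z$ is nondegenerate. The construction is the classical one of \cite{Sone}, except for the layer $\bl^\e$.

\subsection{Interior Expansion}

Let $\pk S=0$ and $\dv U=0$, and put $F=\LL^{-1}[S-v\cdot\nabla_x\MM(U,\Theta)]+p\mh$. By \eqref{gamma},
\[
\br{v\mh,F}=0,\qquad\br{v\otimes v\mh,F}=pI+\br{\hat A,S}-\gamma_1(\nabla U+\nabla U^T),\qquad\br{B,F}=\br{\hat B,S}-\tfrac{d+2}2\gamma_2\nabla\Theta .
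\]
Hence $\pk[v\cdot\nabla_xF]=0$ if and only if $(U,p,\Theta)$ solves \eqref{SF}.

By \eqref{quad}, the pair $(u,\theta)$ solves \eqref{SF} with $S=\Gamma[F_1,F_1]$, for a pressure $p_2$ of mean zero. Define
\begin{equation}\label{F2}
F_2^\circ=\LL^{-1}\big[\Gamma[F_1,F_1]-v\cdot\nabla_xF_1\big]+p_2\mh,\qquad F_2=F_2^\circ+\MM(u_2,\theta_2).
\end{equation}
Here $(u_2,\theta_2)$ solves \eqref{SF} with $S=2\Gamma[F_1,F_2]-v\cdot\nabla_xF_2^\circ$, for a pressure $p_3$ of mean zero. By \eqref{quad}, this is the linearization of \eqref{NSF} at $(u,\theta)$ with a smooth force. Nondegeneracy and the Fredholm alternative give a unique smooth solution for any smooth boundary values with $u_2\cdot n=0$. These values are chosen in \eqref{slip} below. Finally, put
\[
F_3=\LL^{-1}\big[2\Gamma[F_1,F_2]-v\cdot\nabla_xF_2\big]+p_3\mh .
\]
Then $\pk[v\cdot\nabla_xF_3]=0$. For $k=1,2,3$ we have $\iint F_k\mh=0$ and $F_k,\nabla_xF_k\preceq1$.

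\subsection{Matching Procedure}

By \eqref{wall}, $h^\e-\mu_1-\e\mu_2\preceq\e^2$ for small $\e$. Here
\[
\mu_1=\Big(u_{b,1}\cdot v+\theta_{b,1}\frac{|v|^2-d-1}2\Big)\mh,
\]
and $\mu_2/\mh$ is a polynomial in $v$ of degree at most four. The functions $h^\e,\mu_1,\mu_2$ have zero flux, which means $\int_{v\cdot n<0}h\mh\,v\cdot n\,dv=0$. A direct computation gives $(1-\PP)F_1=\mu_1$ on $\gamma_-$.

For $y\in\p\Omega$, put
\[
h_2(y,v)=\mu_2+z[F_1]\mu_1-(1-\PP)F_2^\circ .
\]
This has zero flux, because $\br{v\mh,F_2^\circ}=0$. Let $\Psi(y,\eta,v)$ be the bounded solution of the Milne problem
\[
-(v\cdot n(y))\p_\eta\Psi+\LL\Psi=0,\qquad\Psi(y,0,v)=h_2(y,v)\ \text{ for }v\cdot n<0,\qquad\br{(v\cdot n)\mh,\Psi}=0 .
\]
By Theorem \ref{milne}, it converges as $\eta\to\infty$ to
\[
\Psi_\infty=\Big(a(y)+U(y)\cdot v+\Theta(y)\frac{|v|^2-d-2}2\Big)\mh,\qquad U\cdot n=0 .
\]
Set $\fb=\Psi-\Psi_\infty$, and impose the slip conditions
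\begin{equation}\label{slip}
u_2=U,\qquad\theta_2=\Theta\qquad\text{on }\p\Omega .
\end{equation}
The flux conditions give $z[\Psi|_{\eta=0}]=0$. Also $\MM(u_2,\theta_2)-\Psi_\infty$ is a multiple of $\mh$ on $\p\Omega$. Therefore
\begin{equation}\label{match}
(1-\PP)\big(F_2+\fb|_{\eta=0}\big)=\mu_2+z[F_1]\mu_1\qquad\text{on }\gamma_- .
\end{equation}

The data $h_2(y,\cdot)$ lie in the finite-dimensional space $V$ spanned by $\hat A_{ij}$, $\hat B_i$ and the functions $v^m\mh$ with $|m|\le4$. This space is invariant under orthogonal transformations. Choose locally a smooth orthogonal matrix $O(y)$ with $O(y)n(y)=-e_1$. By uniqueness for the Milne problem,
\begin{equation}\label{frame}
\fb(y,\eta,v)=\sum_ja_j(y)\fb_j(\eta,O(y)v).
\end{equation}
Here the $a_j$ are smooth, and the $\fb_j$ are the decaying parts of the solutions of \eqref{milne-eq} for a basis of $V$. In the same way, $\Psi_\infty$ is smooth in $y$.

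\subsection{Boundary Layer Expansion}

Let $y(x)$ be the boundary point nearest to $x$. Let $\chi(\dd(x))$ be a cutoff which equals one near $\p\Omega$ and is supported where $y(x)$ is smooth. The flat layer is
\[
\fb^\e(x,v)=\chi(\dd(x))\,\fb(y(x),\eta(x),v).
\]
Its incoming value is $b=h_2-\Psi_\infty$. Note that $b(y,v)$ is defined for all $v$ and is smooth in $y$. The corrected layer is
\begin{equation}\label{layer}
\bl^\e=\mathcal S\mathcal S\fb^\e,\qquad\text{where}\qquad\mathcal Sf(x,v)=e^{-\nu t_b}b(x_b,v)+\int_0^{t_b}e^{-\nu s}Kf(x-\e sv,v)\,ds .
\end{equation}

\section{Remainder Estimates}\label{sec4}

We consider the linear problem
\begin{equation}\label{lin}
\e v\cdot\nabla_xf+\LL f=\e S+\Sigma,\qquad f=\PP^\e f+h\ \text{ on }\gamma_-,\qquad\iint f\mh=0,
\end{equation}
where $\pk S=0$. Integration against $\mh$ gives the necessary condition
\begin{equation}\label{compat}
\iint\Sigma\mh\,dv\,dx+\e\int_{\gamma_-}h\mh\,|v\cdot n|\,dv\,dS=0 .
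\end{equation}
Put $\varpi=\e^2+(1+\eta)^{-3}$ and $\|\Sigma\|_*=\|\Sigma/(\nu\varpi)\|$.

\begin{theorem}\label{linear}
Let $\e$ be small, and let $\|S/\nu\|$, $\|\Sigma\|_*$ and $\|h\|$ be finite. Under \eqref{compat}, problem \eqref{lin} has a unique solution $f\in X$, and
\begin{equation}\label{est}
\|f\|\le C\Big(\|T_0S\|+\e|\log\e|\,\|S/\nu\|+\|\Sigma\|_*+\|h\|\Big).
\end{equation}
In particular $\|f\|\ls\|S/\nu\|+\|\Sigma\|_*+\|h\|$. The same holds with $\PP$ in place of $\PP^\e$.
\end{theorem}

The difference $(\PP^\e-\PP)f$ has zero flux and norm $O(\e)\|f\|$. By a Neumann series, it suffices to treat $\PP$, and we do so until the theorem is proved.

Let $f\in X$ be a solution. Write $(\rho,u,\theta)$ for the coefficients of $\pk f$, and set
\[
q=\rho+\theta,\qquad\beta=\|\Sigma\|_*+\|h\|,\qquad Y^2=\beta^2+\beta\|f\|,\qquad e(x)^2=\int_{v\cdot n>0}|(1-\PP)f|^2\,v\cdot n\,dv .
\]
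With suprema over $x_0\in\overline\Omega$, define
\begin{gather*}
N(r)^2=\sup r^{-d}\int_{\Omega_r(x_0)}|f|_\nu^2,\qquad D(r)^2=\sup r^{-d}\int_{\Omega_r(x_0)}|f^\perp|_\nu^2,\\
E(r)^2=\sup r^{1-d}\int_{\p\Omega\cap B_r(x_0)}e^2 .
\end{gather*}
By covering, $N(r)\ls N(r')$ for $r\ge r'$, and likewise for $D$ and $E$. Also $N(r)\ls\|f\|$.

\subsection{Local $L^2$ Estimates}

Fix $r_0>0$ so small that, for $r\le2r_0$, each $\Omega_r(x_0)$ is star-shaped with respect to a ball of radius comparable to $r$. The Bogovskii-Ne\v cas inequality \cite[Section III.3]{Galdi} then gives, uniformly for $W=\Omega_r(x_0)$ and for $W=\Omega$,
\[
\|q-q_W\|_{L^2(W)}\ls\sup\Big\{\int_Wq\dv\phi:\ \phi\in H^1_0(W),\ \|\nabla\phi\|_{L^2}\le1\Big\}.
\]
Here $q_W$ is the mean of $q$ over $W$.

\begin{lemma}\label{energy}
For $\e\le r\le r_0$,
\begin{gather}
r^{-d/2}\|q-q_{\Omega_{2r}(x_0)}\|_{L^2(\Omega_{2r}(x_0))}\ls D(r)+(\e/r)^{1/2}\beta,\label{pressure}\\
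D(r)+(\e/r)^{1/2}E(r)\ls(\e/r)N(r)+\e\|S/\nu\|+(\e/r)^{1/2}Y .\label{cacc}
\end{gather}
Estimate \eqref{pressure} also holds for $r=r_0$ with $\Omega$ in place of $\Omega_{2r}(x_0)$.
\end{lemma}

\begin{proof}
\step{Step 1: Pressure.} The conservation laws for mass and momentum read
\begin{equation}\label{cons}
\e\dv u=\br{\mh,\Sigma},\qquad\nabla q+\dv\br{A,f^\perp}=\e^{-1}\br{v\mh,\Sigma}.
\end{equation}
The boundary condition gives $|u\cdot n|\ls\beta$ on $\p\Omega$. Let $W=\Omega_{2r}(x_0)$. For $\phi\in H^1_0(W)$, Hardy's inequality in $\Omega$ yields
\[
\e^{-1}\int_W\varpi|\phi|\ls\|\e^{-1}\dd\,\varpi\|_{L^2(W)}\|\nabla\phi\|_{L^2}\ls(\e r^{d-1})^{1/2}\|\nabla\phi\|_{L^2}.
\]
Testing the momentum equation with $\phi$ proves \eqref{pressure}. The proof for $W=\Omega$ is the same.

\step{Step 2: Energy.} Take $\zeta\in C_c^\infty(B_{2r}(x_0))$ with $0\le\zeta\le1$, $\zeta=1$ on $B_r(x_0)$, and $|\nabla\zeta|\ls1/r$. Testing \eqref{lin} with $\zeta f$ gives
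\[
\frac\e2\int_{\p\Omega}\zeta\br{(v\cdot n)f,f}+\int_\Omega\zeta\br{\LL f,f}=\frac\e2\int_\Omega\nabla\zeta\cdot\br{vf,f}+\int_\Omega\zeta\br{\e S+\Sigma,f}.
\]
On the boundary, $\br{(v\cdot n)f,f}\ge e^2-CY^2$. Since $\pk S=0$ and $\int_W\varpi\ls\e r^{d-1}$, the last integral is at most
\[
C\e r^dD(r)\|S/\nu\|+C\e r^{d-1}Y^2 .
\]
For the remaining term, use $\br{vf,f}=2uq+O(|f^\perp|_\nu|f|_\nu)$ and write $q=(q-q_W)+q_W$. By \eqref{cons},
\[
\Big|q_W\int_\Omega\nabla\zeta\cdot u\Big|=\Big|q_W\Big(\int_{\p\Omega}\zeta\,u\cdot n-\int_\Omega\zeta\dv u\Big)\Big|\ls r^{d-1}\beta\|f\| .
\]
The part containing $q-q_W$ is bounded by \eqref{pressure}. Divide by $r^d$ and take the supremum over $x_0$. This gives
\[
D(r)^2+\frac\e rE(r)^2\ls\frac\e rN(r)D(r)+\e D(r)\|S/\nu\|+\frac\e rY^2,
\]
and \eqref{cacc} follows from Young's inequality.
\end{proof}

\subsection{Kernel Estimates}

\begin{lemma}\label{dual}
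For $\e\le\ell\le r_0$,
\[
N(\ell)\le C\Big(\|T_0S\|+\beta+E(\ell)+\sum_{r=2^j\ell\le r_0,\ j\ge0}D(r)\Big),
\]
with $C$ independent of $\ell$ and $\e$.
\end{lemma}

\begin{proof}
Denote the sum by $\mathbf D$.

\step{Step 1: Duality identity.} Take $(\varphi,\varphi_0)$ supported in $\Omega_\ell(x_0)$, such that $a=|\varphi|+|\varphi_0|$ satisfies $\|a\|_{L^2}\le\ell^{-d/2}$. Then $\|a\|_{L^1}\ls1$. Solve
\[
-\gamma_1\Delta\phi+\nabla\pi=\varphi,\quad\dv\phi=0,\quad-\tfrac{d+2}2\gamma_2\Delta\tau=\varphi_0,\quad(\phi,\tau)|_{\p\Omega}=0,\quad\int\pi=0 .
\]
Define
\[
\psi_0=\Big(\phi\cdot v+\tau\frac{|v|^2-d-2}2\Big)\mh,\qquad\psi_1=\hat A:\nabla\phi+\hat B\cdot\nabla\tau-\pi\mh .
\]
Then $\LL\psi_0=0$ and $\LL\psi_1=v\cdot\nabla_x\psi_0$. By \eqref{gamma}, $-\br{\pk f,v\cdot\nabla_x\psi_1}=u\cdot\varphi+\theta\varphi_0$. Writing $T_0S=\MM(u_0,\theta_0)$, we also have $\int\br{S,\psi_1}=\int(u_0\cdot\varphi+\theta_0\varphi_0)$. Testing \eqref{lin} with $\e^{-2}(\psi_0+\e\psi_1)$ therefore gives
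\begin{align*}
\int_\Omega\big((u-u_0)\cdot\varphi+(\theta-\theta_0)\varphi_0\big)
&=\int_\Omega\br{f^\perp,v\cdot\nabla_x\psi_1}-\int_{\p\Omega}\br{(v\cdot n)f,\psi_1}+\int_\Omega\br{\Sigma,\e^{-2}\psi_0+\e^{-1}\psi_1}\\
&=:I_1+I_2+I_3 .
\end{align*}
Put $\Xi=|\nabla\phi|+|\nabla\tau|+|\pi|$. By Lemma \ref{green}, $\Xi(x)\ls\int H(x,y)a(y)\,dy$.

\step{Step 2: Estimate of $I_1$.} The pressure $\pi$ drops out, since $v\mh\in\NN$. On $\Omega_{2\ell}(x_0)$ we use the $H^2$ estimate $\|\nabla^2(\phi,\tau)\|_{L^2}\ls\ell^{-d/2}$. Outside this set, \eqref{sol} gives $|\nabla^2(\phi,\tau)|\ls|x-x_0|^{-d}$. A dyadic decomposition yields $|I_1|\ls\mathbf D$.

\step{Step 3: Estimate of $I_2$.} Since $\br{v\mh,\psi_1}=0$, we may replace $f$ by $f-\PP f$. Thus $|I_2|\ls\int_{\p\Omega}(e+\beta)\Xi$, and $\int_{\p\Omega}\Xi\ls1$ by \eqref{Hint}. Let $l=\ell+\dd(x_0)$. Treating $|x-x_0|\le2\ell$ and $|x-x_0|>2\ell$ separately, we find
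\[
\ell^{-d}\int_{\Omega_\ell(x_0)}H(x,y)\,dy\ls l\,(l+|x-x_0|)^{-d}\qquad\text{for }x\in\p\Omega .
\]
Apply the Cauchy-Schwarz inequality for the measure $H\,dy\,dS_x$, and then \eqref{Hint}. This gives
\[
\Big(\int_{\p\Omega}e\,\Xi\Big)^2\ls\int_{\p\Omega}\frac{l\,e^2}{(l+|x-x_0|)^d}\,dS_x\ls\sum_{j\ge0}2^{-j}E(2^jl)^2\ls E(\ell)^2 .
\]

\step{Step 4: Estimate of $I_3$.} Since $\phi$ and $\tau$ vanish on $\p\Omega$, integration along normals and Poincar\'e's inequality give
\[
\int_\Omega\varpi(|\phi|+|\tau|)\ls\e\int_\Omega(1+\eta)^{-2}\,\Xi+\e^2\int_\Omega\Xi .
\]
Hence $|I_3|\ls\beta\int_\Omega\big(1+\e^{-1}(1+\eta)^{-2}\big)\Xi\ls\beta$ by \eqref{Hint}.

\step{Step 5: Synthesis.} By duality, Steps 1--4 bound $\ell^{-d/2}\|(u,\theta)\|_{L^2(\Omega_\ell(x_0))}$ by the right-hand side of the lemma. By covering, they also bound $|\bar\theta|$. Now apply \eqref{pressure} at all dyadic radii to compare the successive means of $q$. This gives
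\[
\ell^{-d/2}\|q-q_\Omega\|_{L^2(\Omega_\ell(x_0))}\ls\mathbf D+\beta .
\]
Finally $q_\Omega=\bar\theta$, because $\int\rho=0$. The part $f^\perp$ contributes $D(\ell)$.
\end{proof}

\subsection{$L^\infty$ Estimates}

\begin{lemma}\label{sup}
Let $\e$ be small. Suppose that $f\in X$ satisfies $|\e v\cdot\nabla_xf+\nu f|\le|Kf|+J\nu/w$, and that $|f-\PP f|\le J/w$ on $\gamma_-$, for a constant $J$. Then
\[
\|f\|\ls N_0+J,\qquad\text{where }N_0=\sup_{x_0}\e^{-d/2}\|f\|_{L^2(\Omega_\e(x_0)\times\R^d)}.
\]
\end{lemma}

\begin{proof}
Put $m(x)=\int|f|\mh\,dv$, $Z=\|z[f]\|_{L^\infty(\p\Omega)}$ and $I=\int_0^{t_b}e^{-\nu s}|Kf|(x-\e sv,v)\,ds$. By \eqref{duhamel} and Lemma \ref{kernel}(b),
\begin{equation}\label{two}
|f|\le e^{-\nu t_b}Z\mh+I+2J/w,\qquad wI\le\delta\|f\|+C(\delta)\int_0^{t_b}\nu e^{-\nu s}m(x-\e sv)\,ds .
\end{equation}
Changing variables $v\mapsto x-\e sv$ on each unit cube gives
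\[
\int\br v^2\mh\,(m\mathbf 1_\Omega)(x-\e sv)\,dv\ls\min\big\{\|f\|,(1+s^{-d/2})N_0\big\}.
\]
Use the first bound for small $s$ and the second otherwise. For any $\delta'>0$ we obtain
\[
\int\br v\mh\,I\,dv\le\delta'\|f\|+C(\delta')N_0 .
\]
On $\gamma_+$, the interior ball condition gives $t_b\ge c\,(v\cdot n)/(\e|v|^2)$. Hence, for small $\e$,
\begin{equation}\label{onebounce}
\sqrt{2\pi}\int_{v\cdot n>0}e^{-\nu t_b}\mu\,v\cdot n\,dv\le\tfrac12 .
\end{equation}
Integrate the first inequality of \eqref{two} in $v$, first on $\gamma_+$ and then in $\Omega$. This gives
\[
Z+\|m\|_{L^\infty}\ls\delta'\|f\|+C(\delta')N_0+J .
\]
On the other hand, \eqref{two} with $\delta=1/2$ gives $\|f\|\ls Z+\|m\|_{L^\infty}+J$. Now take $\delta'$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear}]
\step{Step 1: A priori estimate.} Let $\ell=M\e$ with $M\ge1$. Insert \eqref{cacc} in Lemma \ref{dual}, use $N(r)\ls N(\ell)$, and sum over the $O(|\log\e|)$ dyadic radii. We get
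\[
N(\ell)\le C\Big(M^{-1/2}N(\ell)+\|T_0S\|+\e\big(|\log\e|+M^{1/2}\big)\|S/\nu\|+Y\Big),
\]
with $C$ independent of $M$. Fix $M$ so that $CM^{-1/2}\le1/2$. Since $N_0\ls M^{d/2}N(\ell)$, Lemma \ref{sup} yields
\[
\|f\|\ls\|T_0S\|+\e|\log\e|\,\|S/\nu\|+\beta+(\beta\|f\|)^{1/2}.
\]
This proves \eqref{est} and uniqueness.

\step{Step 2: Existence.} Fix $\e$. For small $\lambda>0$ and $t\in[0,1]$, replace $\LL$ in \eqref{lin} by $\lambda+\nu-tK$ and drop the mass condition. At $t=0$ the problem is solvable, because \eqref{onebounce} makes the equation for $z[f]$ a contraction.

Let $J$ be the sum of the norms of the data. Since $\nu-tK\ge0$, the energy identity gives $\lambda\|f\|_{L^2}^2\ls J(J+\|f\|)$. Lemma \ref{sup}, with $\lambda f$ counted as a source, then gives $\|f\|\le C(\lambda,\e)J$ uniformly in $t$. The method of continuity produces a solution $f_\lambda$ at $t=1$.

By \eqref{compat}, $\iint f_\lambda\mh=0$. We may therefore apply \eqref{est} with $\Sigma-\lambda f_\lambda$ in place of $\Sigma$. As $\|\lambda f_\lambda\|_*\ls\lambda\e^{-2}\|f_\lambda\|$, the family $f_\lambda$ is bounded as $\lambda\to0$. Any weak-$*$ limit solves \eqref{lin}.
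\end{proof}

\subsection{Convergence of the Solution Operators}

Let $T_\e S$ be the solution of \eqref{lin} with $\Sigma=0$ and $h=0$. Let $G_\e$ be the solution with $S=\Sigma=0$ and $h=h^\e$. Let $G_0=\MM(u,\theta)$, where $(u,\theta)$ solves \eqref{SF} with $S=0$ and boundary values $(u_{b,1},\theta_{b,1})$.

\begin{theorem}\label{conv}
We have $\|G_\e-G_0\|\ls\e^{1/2}$ and $\|T_\e S-T_0S\|\ls\e^{1/2}\|S/\nu\|$.
\end{theorem}

\begin{proof}
Let $\dv u=0$. By \eqref{gamma},
\begin{equation}\label{T0}
T_0\big[v\cdot\nabla_x\MM(u,\theta)\big]=\MM(u-U,\theta-\Theta),
\end{equation}
where $(U,\Theta)$ solves \eqref{SF} with $S=0$ and has the same boundary values as $(u,\theta)$. The difference $G_\e-G_0$ solves \eqref{lin} with $S=-v\cdot\nabla_xG_0$, $\Sigma=0$ and $\|h\|\ls\e$. Here $T_0S=0$ by \eqref{T0}, so \eqref{est} gives the first claim.

Now let $\|S/\nu\|\le1$ and $T_0S=\MM(u_0,\theta_0)$. Extended by zero, $(u_0,\theta_0)$ is bounded in $C^{3/4}(\R^d)$, and $\dv u_0=0$ in $\R^d$. Let $(\tilde u,\tilde\theta)$ be its mollification at scale $\e$, and put $\tilde f=\MM(\tilde u,\tilde\theta)$. Then
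\[
\|\tilde f-T_0S\|+\|(\tilde u,\tilde\theta)\|_{L^\infty(\p\Omega)}\ls\e^{3/4},\qquad\|\nabla_x\tilde f\|\ls\e^{-1/4}.
\]
The function $T_\e S-\tilde f$ solves \eqref{lin} with source $S'=S-v\cdot\nabla_x\tilde f$, with $\Sigma=0$ and $\|h\|\ls\e^{3/4}$. By \eqref{T0} and Lemma \ref{green}, $\|T_0S'\|\ls\e^{3/4}$. So \eqref{est} gives $\|T_\e S-\tilde f\|\ls\e^{3/4}|\log\e|$.
\end{proof}

\section{Well-Posedness of the Milne Problem}\label{sec5}

Consider the problem on $\eta>0$
\begin{equation}\label{milne-eq}
v_1\p_\eta\Psi+\LL\Psi=0,\qquad\Psi(0,v)=h(v)\ \text{ for }v_1>0,\qquad\br{v_1\mh,\Psi}=0 .
\end{equation}
The following is essentially the theorem of Bardos, Caflisch and Nicolaenko \cite{BCN}. We include a proof which covers $d=2$ and Gaussian weights. Step 2 follows their argument.

\begin{theorem}\label{milne}
If $h\preceq1$, then \eqref{milne-eq} has a unique solution $\Psi\preceq1$. There is $\Psi_\infty\in\NN$ with $\br{v_1\mh,\Psi_\infty}=0$ such that $\fb=\Psi-\Psi_\infty\preceq e^{-c\eta}$.
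\end{theorem}

\begin{proof}
\step{Step 1: Existence.} Subtracting a multiple of the solution $\mh$, we may assume that $h$ has zero flux. Take a smooth bounded domain which coincides with $\{x_1>0\}$ near the origin. Apply Theorem \ref{linear} with $\PP$ and $S=\Sigma=0$, and with boundary data $h$ near the origin and zero elsewhere.

The rescaled solutions $f(\e x,v)$ and their traces are bounded uniformly in $\e$. A weak-$*$ limit is a solution in the half-space with $f=\PP f+h$. Average it over tangential translations in growing cubes, and take another weak-$*$ limit. The result depends only on $(x_1,v)$. After subtracting $z[f]\mh$, it solves \eqref{milne-eq} and has $\|\Psi\|\ls\|h\|$.

\step{Step 2: $L^2$ decay and uniqueness.} Let $\Psi$ be any solution with $\|\Psi\|<\infty$. From $\frac d{d\eta}\br{v_1\Psi,\Psi}=-2\br{\LL\Psi,\Psi}$ we get $|\Psi^\perp|_\nu\in L^2(0,\infty)$.

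The conservation laws show that $\rho+\theta+\br{A_{11},\Psi^\perp}$ is constant, and so are $\br{B_1,\Psi}$ and $\br{A_{1j},\Psi}$ for $j\ge2$. The latter constants lie in $L^2(0,\infty)$, so they vanish. Testing with $\hat A_{1j}$ and $\hat B_1$ then shows that
\[
\gamma_1u_j+\br{v_1\hat A_{1j},\Psi^\perp}\quad(j\ge2)\qquad\text{and}\qquad\tfrac{d+2}2\gamma_2\theta+\br{v_1\hat B_1,\Psi^\perp}
\]
are constant. Also $u_1=0$. These constants define $\Psi_\infty\in\NN$ such that $|\fb|_\nu\ls|\Psi^\perp|_\nu$.

The function $J=\br{v_1\fb,\fb}$ satisfies $|J|\ls|\fb|_\nu^2\ls-J'$ and is integrable. Hence $J$ decays exponentially, and $\int_\eta^\infty|\fb|_\nu^2\ls e^{-c\eta}$.

If $h=0$, then $\br{v_1\Psi,\Psi}$ is nonincreasing and is nonpositive at $\eta=0$. Its limit is $\br{v_1\Psi_\infty,\Psi_\infty}=0$. Thus $\Psi^\perp=0$, so $\Psi=\Psi_\infty$, and the boundary condition gives $\Psi=0$. This proves uniqueness. Since $\varrho$ was arbitrary, $\Psi\preceq1$.

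\step{Step 3: Pointwise decay.} The equation gives $\big|\frac d{d\eta}\br{|v_1|\fb,\fb}\big|\ls|\fb|_\nu^2$, so $\br{|v_1|\fb,\fb}\ls e^{-c\eta}$. Interpolating with $\fb\preceq1$, we get $\|w\fb(\eta)\|_{L^3_v}\ls e^{-c\eta}$ for each $\varrho<1/4$, with a smaller $c$. Since $|b|^{-1}\in L^{3/2}_{\rm loc}(\R^d)$, estimate \eqref{kbound} gives $K\fb\preceq e^{-c\eta}$. Integration along characteristics yields
\begin{equation}\label{flat}
\fb(\eta,v)=\int_0^\infty e^{-\nu s}\Phi(\eta-sv_1,v)\,ds,\qquad
\Phi(\zeta,v)=\begin{cases}K\fb(\zeta,v),&\zeta>0,\\ \nu\,(h-\Psi_\infty)(v),&\zeta<0 .\end{cases}
\end{equation}
For small $c$ we have $e^{-\nu s/2}e^{-c(\eta-sv_1)_+}\le e^{-c\eta}$. The claim follows.
\end{proof}

\section{Regularity of the Boundary Layer}\label{sec6}

\subsection{Estimates of Normal and Tangential Derivatives}

\begin{lemma}\label{reg}
The layer $\fb(y,\eta,v)$ of Section \ref{sec3} satisfies $|\p_\eta K\fb|+|\nabla_yK\fb|\preceq\eta^{-1/2}e^{-c\eta}$.
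\end{lemma}

\begin{proof}
By \eqref{frame}, it suffices to consider a solution of \eqref{milne-eq} with $h\in V$. We must bound the derivative of $K\fb$ in $\eta$ and its Lipschitz constant on the spheres $|v|=\text{const}$. The elements of $V$ satisfy the H\"older bound of Lemma \ref{kernel}(c), since $\nu\hat A=K\hat A+A$ and $\nu\hat B=K\hat B+B$.

\step{Step 1: H\"older continuity.} The equation gives $\p_\eta\fb\preceq|v_1|^{-1}e^{-c\eta}$. Hence, for $0\le\eta\le\eta'$,
\[
\fb(\eta)-\fb(\eta')\preceq|v_1|^{-1/2}|\eta-\eta'|^{1/2}e^{-c\eta}.
\]
By Lemma \ref{kernel}(c) and (d), the function $\Phi$ in \eqref{flat} is $\frac12$-H\"older in $(\zeta,v)$ on each side of $\zeta=0$, with constant $\preceq e^{-c\zeta_+}$.

\step{Step 2: Normal derivative.} By \eqref{flat},
\[
v_1\p_\eta\fb=\int_0^\infty\nu e^{-\nu s}\big(\Phi(\eta,v)-\Phi(\eta-sv_1,v)\big)\,ds .
\]
Where $\eta-sv_1>0$ we use Step 1. Elsewhere we use $1\le(s|v_1|/\eta)^{1/2}$. After decreasing $c$, this gives $\p_\eta\fb\preceq|v_1|^{-1/2}\eta^{-1/2}e^{-c\eta}$. Now apply Lemma \ref{kernel}(d).

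\step{Step 3: Rotations.} Compare \eqref{flat} at $v$ and $v'$, where $|v-v'|\le1$. Step 1 applies unless $\eta-sv_1$ and $\eta-sv_1'$ have opposite signs. The set of such $s$ has $e^{-cs}ds$-measure at most $C\min\{1,|v-v'|/\eta\}$. Indeed, $t\mapsto e^{-c\eta/t}\mathbf 1_{t>0}$ is bounded and has Lipschitz constant $C/\eta$. Therefore
\[
\fb(\eta,v)-\fb(\eta,v')\preceq\eta^{-1/2}e^{-c\eta}|v-v'|^{1/2}.
\]
The second part of Lemma \ref{kernel}(c) completes the proof.
\end{proof}

\subsection{Comparison along Characteristics}

\begin{theorem}\label{compare}
The layer \eqref{layer} equals $b$ on $\gamma_-$ and satisfies
\[
\bl^\e\preceq e^{-c\eta},\qquad\e v\cdot\nabla_x\bl^\e+\LL\bl^\e\preceq\e e^{-c\eta}.
\]
Moreover, $\int w|\bl^\e-\fb^\e|\,dv\ls\e e^{-c\eta}$ in $\Omega$ and on $\p\Omega$.
\end{theorem}

\begin{proof}
Since $\dd$ is $1$-Lipschitz, for small $c$ and $0\le s\le t_b$ we have
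\begin{equation}\label{shift}
e^{-\nu s/2}e^{-c\eta(x-\e sv)}\le e^{-c\eta(x)}.
\end{equation}
So $\mathcal S$ preserves the bound $\preceq e^{-c\eta}$. Put $\mathcal D_1=\mathcal S\fb^\e-\fb^\e$ and $\mathcal D_2=\bl^\e-\mathcal S\fb^\e$. Then
\begin{equation}\label{D2}
\mathcal D_2=\int_0^{t_b}e^{-\nu s}K\mathcal D_1(x-\e sv,v)\,ds,\qquad\e v\cdot\nabla_x\bl^\e+\LL\bl^\e=-K\mathcal D_2 .
\end{equation}

\step{Step 1: Pointwise estimate of $\mathcal D_1$.} If $\eta=\eta(x)>\e^{-1/2}$, then $\mathcal D_1\preceq\e e^{-c\eta}$ with a smaller $c$. Assume now that $\eta\le\e^{-1/2}$, and let $y=y(x)$ and $t=-v\cdot n(y)$. Both $\mathcal S\fb^\e$ and $\fb^\e$ have the form $\int_0^\infty e^{-\nu s}(\cdots)\,ds$:
\begin{itemize}
\item For $\mathcal S\fb^\e$, the integrand is $K\fb^\e(x-\e sv,v)$ if $s<t_b$, and $\nu b(x_b,v)$ if $s>t_b$.
\item For $\fb^\e$, put $\zeta=\eta-st$. The integrand is $K\fb(y,\zeta,v)$ if $\zeta>0$, and $\nu b(y,v)$ if $\zeta<0$.
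\end{itemize}
The range $s|v|>\e^{-1/2}$ contributes $\preceq\e e^{-c\eta}$. In the remaining range, the segment from $x$ to $x-\e sv$ stays within $2\e^{1/2}$ of $y$. Let $\eta_s$ be the signed distance of $x-\e sv$ from $\p\Omega$, divided by $\e$ and positive inside $\Omega$. Taylor's formula gives
\[
|\eta_s-\zeta|\le\sigma:=C_0\e s^2|v|^2 .
\]
There are three cases.

If $\zeta>2\sigma$, then for $0<s'\le s$ we have $\eta_{s'}\ge(s'/s)\zeta-C_0\e s'^2|v|^2>0$. So $s<t_b$ and $\eta_s\ge\zeta/2$. Also $|y(x-\e sv)-y|\ls\e s|v|$. By Lemma \ref{reg}, the two integrands differ by $\preceq\e(s+s^2)\zeta^{-1/2}e^{-c\zeta}$.

If $\zeta<-2\sigma$, then $\eta_s<0$, so $t_b<s$. Since $\eta<s|v|$, we have $|x_b-y|\le2\e s|v|$. The integrands differ by $\preceq\e s$.

If $|\zeta|\le2\sigma$, we bound the integrands separately. In this case $|v|^2\ge|t-\eta/s|/(2C_0\e s)$. Giving up a small part of the Gaussian factor in $v$ therefore yields a factor $e^{-c|t-\eta/s|/(\e s)}$.

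In each case $e^{-\nu s/2}$ supplies a factor $e^{-c\eta}$, as in \eqref{shift}. We conclude that $\mathcal D_1\preceq e^{-c\eta}\kappa(t)$, where
\[
\kappa(t)=\int_0^\infty e^{-cs}\Big(\e+\e|t-\eta/s|^{-1/2}+e^{-c|t-\eta/s|/(\e s)}\Big)\,ds .
\]

\step{Step 2: Averages of $\mathcal D_1$.} We have $\int e^{-ct^2}\kappa\,dt\ls\e$, and hence $\int w|\mathcal D_1|\,dv\ls\e e^{-c\eta}$. Next, we use the elementary bound
\[
\int_\R|t-t_0|^{-1/4}e^{-|t-a|/\lambda}\,dt\ls\lambda|t_0-a|^{-1/4}.
\]
Uniformly in $t_0$, it gives
\[
\int_\R|t-t_0|^{-1/4}e^{-ct^2}\kappa(t)\,dt\ls\e+\e\eta^{-1/4}\int_0^\infty\frac{s^{5/4}e^{-cs}}{|1-st_0/\eta|^{1/4}}\,ds\ls\e(1+\eta^{-1/4}).
\]
By Lemma \ref{kernel}(d), $K\mathcal D_1\preceq\e\eta^{-1/4}e^{-c\eta}$, with a smaller $c$.

\step{Step 3: Estimate of $\mathcal D_2$.} By \eqref{D2} and \eqref{shift},
\[
\mathcal D_2\preceq\e e^{-c\eta}\int_0^\infty e^{-\nu_0s/2}\,(\eta^{-1/4}\mathbf 1_\Omega)(x-\e sv)\,ds .
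\]
For every ball of radius $r$ we have $\int_{\Omega\cap B_r}\dd^{-3/4}\ls r^{d-3/4}$. So, as a function of $v$, the factor $(\eta^{-1/4}\mathbf 1_\Omega)(x-\e sv)$ has $L^3$ norm at most $Cs^{-1/4}$ on every unit ball. H\"older's inequality now gives $\int w|\mathcal D_2|\,dv\ls\e e^{-c\eta}$. Together with \eqref{kbound} and $|\xi-v|^{-1}\in L^{3/2}_{\rm loc}$, it also gives $K\mathcal D_2\preceq\e e^{-c\eta}$. Since $\bl^\e-\fb^\e=\mathcal D_1+\mathcal D_2$, the theorem follows.
\end{proof}

\section{Hydrodynamic Limits}\label{sec7}

\begin{proof}[Proof of Theorem \ref{main}]
\step{Step 1: Fixed-point formulation.} For $\e\ge0$, define
\[
\AAA_\e(g)=G_\e+T_\e\Gamma[g,g].
\]
For $\e>0$, the fixed points of $\AAA_\e$ in $X$ are the solutions of \eqref{small}. By \eqref{quad} and elliptic regularity, the fixed points of the compact map $\AAA_0$ are the elements of $\mathcal Z$. By Theorem \ref{conv} and \eqref{bilinear},
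\begin{equation}\label{C1}
\|\AAA_\e-\AAA_0\|_{C^1(\{\|g\|\le R\})}\le C(R)\,\e^{1/2}.
\end{equation}

\step{Step 2: Existence.} Suppose that $g=t\AAA_0(g)$ with $t\in[0,1]$. Then $g=\MM(u,\theta)$, where $(u,\theta)$ solves \eqref{NSF} with the boundary values and the convection terms multiplied by $t$. The flux of $u_{b,1}$ through each component of $\p\Omega$ is zero. So the Leray-Hopf estimate \cite[Section IX.4]{Galdi} bounds $u$ in $H^1$, uniformly in $t$. Regularity theory and the maximum principle then give $\|g\|<R_1$ for some $R_1$. Hence $I-\AAA_0$ has Leray-Schauder degree one on the ball of radius $R_1$. In particular, $\mathcal Z$ is nonempty and compact.

For $\|g_0\|\le R_1$, estimate \eqref{C1} and the contraction principle give a solution $r_\e(g_0)$ of
\[
r=(\AAA_\e-\AAA_0)(g_0+r).
\]
It is continuous in $g_0$ and has norm $O(\e^{1/2})$. The map $g_0\mapsto\AAA_0(g_0+r_\e(g_0))$ is compact and converges uniformly to $\AAA_0$. By stability of the degree, it has a fixed point $g_0$ for small $\e$. Then $g=g_0+r_\e(g_0)$ solves \eqref{small}, and $\|g\|\le R_0:=R_1+1$.

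\step{Step 3: Convergence.} Let $g$ solve \eqref{small} with $\|g\|\le R$. By \eqref{C1}, $\|g-\AAA_0(g)\|\ls\e^{1/2}$. Since $\AAA_0$ is compact, $\operatorname{dist}(g,\mathcal Z)\to0$ as $\e\to0$, uniformly over such solutions.

The map $I-\AAA_0$ is analytic and Fredholm of index zero. Near any point of $\mathcal Z$, the Lyapunov-Schmidt reduction gives analytic coordinates in which it reads $(a,y)\mapsto(\phi(a,y),y)$, with $a$ and $\phi$ finite-dimensional. The inequality of \L ojasiewicz \cite{Loj} states that, locally and for some $\alpha'\in(0,1]$,
\[
\operatorname{dist}\big(a,\{\phi(\cdot,0)=0\}\big)\ls|\phi(a,0)|^{\alpha'}.
\]
Since $|\phi(a,0)|\le|\phi(a,y)|+C\|y\|$, we obtain $\operatorname{dist}(g,\mathcal Z)\ls\|g-\AAA_0(g)\|^{\alpha'}$ near that point. A finite covering of $\mathcal Z$ gives the rate in (i).

\step{Step 4: Positivity.} Let $g$ be as in Step 3, and put $j=\max\{-\fs^\e,0\}/\mh\le\e|g|$. On $\{j>0\}$ we have $\mh<\e R/w$, so $|v|^2\ge c|\log\e|$ there. For small $\e$, the collision frequency of $\fs^\e$ is at least $\nu/2$, and the incoming value $\mu_b^\e(1+\e z[g])$ is positive.

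The positive part of $\fs^\e$ is at most $\mu+\e\mh|g|$. Hence the gain part $Q_+$ of $Q$ satisfies
\[
\mu^{-1/2}Q_+[\fs^\e,\fs^\e]\ge-K_2j-C\e R\,\nu\|j\|/w\ge-C(1+\e R\nu)\|j\|/w .
\]
Duhamel's formula for $\fs^\e$ now gives $wj\le C(\nu^{-1}+\e R)\|j\|$. Restricting to $\{j>0\}$, we get
\[
\|j\|\le C\big(|\log\e|^{-1/2}+\e R\big)\|j\| ,
\]
so $j=0$ for small $\e$. The gain term is then nonnegative, and the same formula shows that $\fs^\e>0$. This proves (i).

\step{Step 5: Local uniqueness and stability.} Let $F_1=\MM(u,\theta)$ be nondegenerate, and put $\Lambda=I-\AAA_0'(F_1)$. An element of its kernel has the form $\MM(U,\Theta)$, where $(U,\Theta)$ solves the linearization of \eqref{NSF} with zero boundary values. Thus $U=0$, and then $\Theta=0$ by the maximum principle. As $\AAA_0'(F_1)$ is compact, $\Lambda$ is invertible.

By \eqref{C1}, there is $\delta_0>0$ such that, for small $\e$, the map $g\mapsto g-\Lambda^{-1}(g-\AAA_\e(g))$ is a $\frac12$-contraction of the ball $\|g-F_1\|\le\delta_0$ into itself. Hence \eqref{small} has exactly one solution $g$ in this ball, and
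\begin{equation}\label{stab}
\|g-g_a\|\ls\|g_a-\AAA_\e(g_a)\|\qquad\text{whenever }\|g_a-F_1\|\le\delta_0 .
\end{equation}

\step{Step 6: Remainder.} Take
\[
g_a=F_1+\e(F_2+\bl^\e)+\e^2F_3-m_\e\mh,\qquad m_\e=\frac\e{|\Omega|}\iint\bl^\e\mh=O(\e^2).
\]
Then $\iint g_a\mh=0$. By \eqref{bilinear},
\[
\Gamma[g_a,g_a]=\Gamma[F_1,F_1]+2\e\Gamma[F_1,F_2+\bl^\e]+\e^2\Gamma_r,\qquad\pk\Gamma_r=0,\qquad\|\Gamma_r/\nu\|\ls1 .
\]
By the definitions of $F_2$ and $F_3$, the function $g_a-\AAA_\e(g_a)$ solves \eqref{lin} with
\begin{align*}
S&=\e^2(v\cdot\nabla_xF_3-\Gamma_r),\\
\Sigma&=\e\,(\e v\cdot\nabla_x+\LL)\bl^\e-2\e^2\Gamma[F_1,\bl^\e],\\
h&=g_a-\PP g_a-h^\e(1+\e z[g_a]).
\end{align*}
We have $\pk S=0$ and $\|S/\nu\|\ls\e^2$. Theorem \ref{compare} gives $\|\Sigma\|_*\ls\e^2$. On $\gamma_-$, the identity $(1-\PP)F_1=\mu_1$ and \eqref{match} leave
\[
h=-\e\,z[\bl^\e-\fb^\e]\mh+O(\e^2).
\]
So $\|h\|\ls\e^2$, again by Theorem \ref{compare}.

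Theorem \ref{linear} and \eqref{stab} yield $\|g-g_a\|\ls\e^2$. This is the first estimate in (iii), and it implies the upper bound in (ii). The second estimate in (iii) follows from the last claim of Theorem \ref{compare}.

\step{Step 7: Sharpness.} By (iii), $\e^{-2}(f^\e-\e F_1)\to F_2$ uniformly on compact subsets of $\Omega$. It therefore suffices to show that $F_2^\perp\equiv0$ implies $(u,\theta)\equiv0$. By \eqref{quad} and \eqref{F2},
\[
F_2^\perp=\tfrac12(F_1^2/\mh)^\perp-\hat A:\nabla u-\hat B\cdot\nabla\theta .
\]
The radial function $\psi=(|v|^4\mh)^\perp\ne0$ is orthogonal to $\hat A$ and $\hat B$. Hence $\br{F_2^\perp,\psi}=\frac18\theta^2\br{\psi,\psi}$, and $\theta\equiv0$. Pairing with $A$ gives
\[
u\otimes u-\tfrac1d|u|^2I=\gamma_1(\nabla u+\nabla u^T).
\]
Contract this with $\nabla u$ and integrate over $\Omega$. The left-hand side contributes zero, because $\dv u=0$ and $u\cdot n=0$ on $\p\Omega$. So $\nabla u+\nabla u^T=0$. Then $u\otimes u=|u|^2I/d$, which forces $u\equiv0$ since $d\ge2$.
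\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} L. Arkeryd and A. Nouri, \emph{On a Taylor-Couette type bifurcation for the stationary nonlinear Boltzmann equation}, J. Stat. Phys. 124 (2006).

\bibitem{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem{BCN} C. Bardos, R. Caflisch and B. Nicolaenko, \emph{The Milne and Kramers problems for the Boltzmann equation of a hard sphere gas}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{BGL} C. Bardos, F. Golse and C. D. Levermore, \emph{Fluid dynamic limits of kinetic equations I}, J. Stat. Phys. 63 (1991).

\bibitem{ChoiDong} J. Choi and H. Dong, \emph{Green functions for pressure of Stokes systems}, arXiv:1903.03832.

\bibitem{DLYZ} R. Duan, S. Liu, T. Yang and Z. Zhang, \emph{Heat transfer problem for the Boltzmann equation in a channel with diffusive boundary condition}, arXiv:2204.09587.

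\bibitem{EGKM} R. Esposito, Y. Guo, C. Kim and R. Marra, \emph{Stationary solutions to the Boltzmann equation in the hydrodynamic limit}, Ann. PDE 4 (2018); arXiv:1502.05324.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier-Stokes Equations: Steady-State Problems}, 2nd ed., Springer, 2011.

\bibitem{Glassey} R. T. Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, 1996.

\bibitem{Guo} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. 197 (2010).

\bibitem{GuoWu} Y. Guo and L. Wu, \emph{$L^2$ diffusive expansion for neutron transport equation}, preprint, 2023.

\bibitem{Loj} S. \L ojasiewicz, \emph{Sur le probl\`eme de la division}, Studia Math. 18 (1959).

\bibitem{OuyangWu} Z. Ouyang and L. Wu, \emph{Diffusive limit of the Boltzmann equation in bounded domains}, arXiv:2304.01129.

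\bibitem{Polygon} Z. Ouyang and L. Wu, \emph{Kinetic wedge layers and diffusive limit of neutron transport in polygonal domains}, arXiv:2609.00698.

\bibitem{Sol} V. A. Solonnikov, \emph{On Green's matrices for elliptic boundary value problems I, II}, Trudy Mat. Inst. Steklov 110 (1970) and 116 (1971).

\bibitem{Sone} Y. Sone, \emph{Molecular Gas Dynamics: Theory, Techniques, and Applications}, Birkh\"auser, 2007.

\bibitem{Wu} L. Wu, \emph{Boundary layer of the Boltzmann equation in 2-dimensional convex domains}, Anal. PDE 14 (2021); arXiv:1805.07771.

\bibitem{WuGuo} L. Wu and Y. Guo, \emph{Geometric correction for diffusive expansion of steady neutron transport equation}, Comm. Math. Phys. 336 (2015).

\bibitem{WuOuyang} L. Wu and Z. Ouyang, \emph{Asymptotic analysis of Boltzmann equation in bounded domains}, arXiv:2008.10507.

\end{thebibliography}

\end{document}
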